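# The full upper-tail large deviation principle for the stochastic heat equation in all clustering regimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsai computed the fixed-time multi-point moment Lyapunov exponents of the stochastic heat equation (SHE) in the clustering regimes, using a large deviation principle (LDP) for attractive Brownian particles. We prove an LDP for the whole four-parameter Green's function of the SHE. It holds in Tsai's regimes, in the hyperbolic regime, and throughout the moderate deviation range. It gives all multi-time, multi-point moment exponents for real powers and general initial data, and it settles two conjectures of Lin and Tsai. We also lift Tsai's particle LDP from time marginals to path space.

## 1. Introduction

Let $Z(s,x;t,y)$ be the fundamental solution of $\partial_tZ=\frac12\partial_{yy}Z+\eta Z$, where $\eta$ is space-time white noise. As in [T], we scale time by $T$, space by $NT$, and powers of $Z$ by $N$. Limits are taken along any sequence of positive reals $(N,T)$ such that
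$$H:=N^2T\to\infty,\qquad V:=N^3T\to\infty. \tag{1}$$
Here $H$ is the scale of $\log Z$ and $V$ is the speed.

Tsai assumes $H\to\infty$ and $N\to\infty$. Condition (1) also allows the hyperbolic regime $N=1$ and the moderate regime $T^{-1/3}\ll N\ll1$. Fixed $H$ is the weak-noise regime, which has a different rate function [LT1].

### Previous results

- Tsai [T, Theorem 2.3 and Corollary 2.5] proved an LDP for the time marginals of attractive Brownian particles. He deduced the fixed-time multi-point exponents for delta-like initial data when $N\to\infty$.
- Lin [L] obtained these exponents for $N=1$, delta data and integer powers. For $N=1$ and real positive powers, the one-point exponents are in [DT1, GL].
- Ganguly and Hegde [GH] proved sharp upper-tail bounds at a single time, for times bounded away from zero.
- Lin and Tsai [LT2] proved the fixed-time $n$-point LDP and the space-time limit shape, for strictly concave configurations and $N\to\infty$. Their Conjecture 1.2 removes both restrictions. Their Conjecture 1.3 predicts symmetry breaking for two-delta data.
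- At zero temperature, Das, Dauvergne and Virág [DDV] proved a metric-level LDP for the directed landscape. Das and Tsai [DT2] solved its narrow-wedge variational problem. See [Ag, Ve] for last and first passage percolation.

To my knowledge, no LDP for the space-time field of the SHE was known in any regime (1).

### New results

Let $\Delta=\{u=(s,x;t,y):0\le s\le t\le1\}$ and $|u|=t-s$. Give $C(\Delta)$ the topology of locally uniform convergence. Let $\mathcal Z$ be $Z$ divided by the heat kernel, and put
$$\mathcal Z_u=\mathcal Z(Ts,NTx;Tt,NTy),\qquad \mathsf g(u)=\frac1H\Big(\log\mathcal Z_u+\frac{T|u|}{24}\Big).$$
For $|u|>0$ let $d(u)=-(y-x)^2/(2|u|)$ and $\mathsf h=d+\mathsf g$. Thus
$$e^{H\mathsf h(u)}=\sqrt{2\pi T|u|}\,e^{T|u|/24}\,Z(Ts,NTx;Tt,NTy).$$

A *path* is an absolutely continuous function $\gamma$ with $\dot\gamma\in L^2$. Paths on subintervals are extended to $[0,1]$ by constants. A *network* is a Borel function $\rho:[0,1]\times\mathbb R\to[0,\infty)$ that vanishes off the graphs of countably many paths. We identify networks that agree outside a null set of times. With $\kappa=4\sqrt2/3$, define
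$$K(\rho)=\kappa\int_0^1\sum_x\rho(t,x)^{3/2}\,dt,\qquad e_\rho(u)=\sup_{\gamma_s=x,\ \gamma_t=y}\int_s^t\Big(\rho(r,\gamma_r)-\frac{\dot\gamma_r^2}2\Big)dr .$$
Let $g_\rho=e_\rho-d$, with $g_\rho(u)=0$ when $|u|=0$.

**Theorem 1.** *Under (1), $\mathsf g$ satisfies the LDP in $C(\Delta)$ with speed $V$ and a good rate function $I$. For every network with $K(\rho)<\infty$, we have $g_\rho\in C(\Delta)$ and $I(g_\rho)=K(\rho)$. At every other $g$, $I(g)=\infty$.*

After the substitution $\tilde e(s,x;t,y)=2^{1/3}e(s,2^{1/3}x;t,2^{1/3}y)$, this is the rate function of [DDV] on the time window $[0,1]$.

An *initial datum* consists of a time $s\in[0,1)$ and Borel measures $\nu=\nu_{N,T}$ on $\mathbb R$ with a *profile* $f$. This means that $f:\mathbb R\to[-\infty,\infty)$, $f\not\equiv-\infty$, $f(x)\le C(1+|x|)$, and
$$\frac1H\log\int e^{H\varphi}\,d\nu\to\sup(\varphi+f) \tag{2}$$
for every continuous $\varphi$ with $\limsup_{|x|\to\infty}\varphi(x)/x^2<0$. For $t>s$ put
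$$\mathsf h^\nu(t,y)=\frac1H\log\int e^{H\mathsf h(s,x;t,y)}\nu(dx),\qquad h^f_\rho(t,y)=\sup_x\{f(x)+e_\rho(s,x;t,y)\}.$$
Finite sums of point masses qualify. So does $\nu(dx)=\sqrt H e^{Hf(x)}dx$, if $f$ obeys the growth bound, is continuous on a nondegenerate closed interval (possibly $\mathbb R$), and equals $-\infty$ outside it. In that case $e^{H\mathsf h^\nu}$ is $\sqrt{2\pi(t-s)}\,e^{T(t-s)/24}$ times the SHE solution started from $e^{Hf(\cdot/NT)}$.

**Theorem 2.** *Assume (1), and let $(s_i,\nu_i)$, $i\le n$, be initial data with profiles $f_i$.*

*(a) The heights $(\mathsf h^{\nu_i})_i$ satisfy the LDP in $\prod_iC((s_i,1]\times\mathbb R)$ with speed $V$ and good rate function $(h_i)_i\mapsto\inf\{K(\rho):h^{f_i}_\rho=h_i\text{ for all }i\}$.*

*(b) For all $t_i\in(s_i,1]$ and $y_i,m_i\in\mathbb R$,*
$$\lim\frac1V\log\mathbb E\prod_i\big(e^{H\mathsf h^{\nu_i}(t_i,y_i)}\big)^{Nm_i}=\sup_{K(\rho)<\infty}\Big\{\sum_im_ih_\rho^{f_i}(t_i,y_i)-K(\rho)\Big\}. \tag{3}$$
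*If all $m_i>0$, this equals*
$$\sup_{\gamma_i(t_i)=y_i}\Big\{\sum_im_i\Big(f_i(\gamma_i(s_i))-\frac12\int_{s_i}^{t_i}\dot\gamma_i^2\Big)+\frac1{24}\int_0^1\sum_xm(r,x)^3\,dr\Big\}, \tag{4}$$
*where $m(r,x)=\sum_im_i\mathbf 1\{s_i\le r\le t_i,\ \gamma_i(r)=x\}$.*

The exponents of [T] and [L] are special cases of (4), with one source and one terminal time.

For the next statement, let $\|\cdot\|_{(R)}$ be the supremum norm on $[1/R,1]\times[-R,R]$. We say that events $E_\varepsilon$ *have rate* $\mathcal E$ if $\lim_{\varepsilon\to0}\limsup|V^{-1}\log\mathbb P(E_\varepsilon)+\mathcal E|=0$.

**Corollary 3.** *Assume (1).*

*(a) Let $\Lambda$ be a finite union of points and compact intervals, and let $\psi:\Lambda\to\mathbb R$. Minimize $\frac12\int(\phi'(x)^2-x^2)\,dx$ over locally absolutely continuous $\phi\ge-x^2/2$ with $\phi|_\Lambda=\psi$ and $\phi=-x^2/2$ for large $|x|$. Suppose the minimum $\mathcal E_*$ is finite. Let $\phi_*$ be the minimizer, and put*
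$$h_*(t,x)=\inf_y\Big\{\phi_*(y)+\frac{(x-y)^2}{2(1-t)}\Big\},\qquad h_*(1,\cdot)=\phi_*.$$
*Then $E_\varepsilon=\{\sup_\Lambda|\mathsf h(0,0;1,\cdot)-\psi|\le\varepsilon\}$ has rate $\mathcal E_*$, and for every $R\ge1$,*
$$\limsup_{\varepsilon\to0}\limsup\frac1V\log\mathbb P\big(\|\mathsf h(0,0;\cdot)-h_*\|_{(R)}>1/R\ \big|\ E_\varepsilon\big)<0.$$

*(b) Let $s=0$, $\nu=\delta_{-1}+\delta_1$ and $r>-\frac12$. Put*
$$\rho_\pm=(r+\tfrac12)\mathbf 1\{x=\pm(1-t)\},\qquad h_\pm=\max\{e_{\rho_\pm}(0,\pm1;\cdot),\ d(0,\mp1;\cdot)\}.$$
*Then $E_\varepsilon=\{|\mathsf h^\nu(1,0)-r|\le\varepsilon\}$ has rate $\kappa(r+\frac12)^{3/2}$. For both signs and all large $R$,*
$$\lim_{\varepsilon\to0}\limsup\big|\mathbb P(\|\mathsf h^\nu-h_\pm\|_{(R)}\le1/R\mid E_\varepsilon)-\tfrac12\big|=0 .$$

Part (a) with finite $\Lambda$ is Conjecture 1.2 of [LT2], and part (b) is Conjecture 1.3. The centering by $Tt/24$ is necessary when $N$ is bounded. In (b), $R$ must be large enough to separate the two shapes.

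Finally, let $N$ be an integer and consider Tsai's particles
$$dX_i=\tfrac12\sum_{j=1}^N\operatorname{sgn}(X_j-X_i)\,ds+dB_i,\qquad \operatorname{sgn}0=0.$$
Put $\gamma_i(s)=X_i(Ts)/(NT)$ and $\Phi[\mu](x)=\frac12\int\operatorname{sgn}(x'-x)\,\mu(dx')$. For a probability measure $\Pi$ on $C[0,1]$ with time marginals $\Pi_s$, let
$$\mathcal J(\Pi)=\frac12\int\Pi(d\gamma)\int_0^1\big(\dot\gamma_s-\Phi[\Pi_s](\gamma_s)\big)^2ds,$$
with $\mathcal J(\Pi)=\infty$ unless $\Pi$ is carried by paths.

**Theorem 4.** *Let $N,H\to\infty$. Suppose the starting points $x_i=\gamma_i(0)$ are deterministic and $\frac1N\sum_i\delta_{x_i}\Rightarrow\mu$. Then $\Pi^N=\frac1N\sum_i\delta_{\gamma_i}$ satisfies the LDP in the weak topology with speed $V$. The good rate function is $\mathcal J$ on $\{\Pi_0=\mu\}$ and $\infty$ elsewhere.*

The LDP of [T, Theorem 2.3] is the image of this one under $\Pi\mapsto(\Pi_s)_s$, after scaling the mass and time horizon to one.

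**Method.** From [DDV] we take the plan of combining one-point tails, independence of distant regions, and strict monotonicity of the rate. At positive temperature this needs regularity and localization estimates that are uniform over (1), which we prove in Section 3. We then identify every subsequential rate function directly, so the proof of Theorem 1 uses no theorem of [DDV].

## 2. Inputs and one-point estimates

We assume $H\ge1$ and $V\ge128$. The $L^k(\mathbb P)$ norm is $\|\cdot\|_k$. The *chord* of $u$ is the segment joining its endpoints. Under $\mathsf P_u$, $\beta$ is a Brownian bridge with diffusivity $1/H$ between these endpoints.

**Basic properties** [AJRS]. The field $\mathcal Z$ has a continuous, strictly positive version on $\{s\le t\}$, equal to $1$ when $s=t$. Its law is invariant under translations, shears, spatial reflection and time reversal. For $s<r<t$ it satisfies the Chapman–Kolmogorov identity
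$$e^{H\mathsf g(u)}=\mathsf E_u\exp\big(H\mathsf g(s,x;r,\beta_r)+H\mathsf g(r,\beta_r;t,y)\big). \tag{5}$$

**Spatial increments.** Wu [W, Theorem 2.8(i)], applied to the top curve of the KPZ line ensemble, gives for all $\tau>0$ and $k\ge1$
$$\|\log\mathcal Z(0,0;\tau,x)-\log\mathcal Z(0,0;\tau,x')\|_k\le\sqrt{k|x-x'|}.$$
Since $VNT=H^2$, the symmetries yield
$$\|\mathsf g(s,x;t,y)-\mathsf g(s,x';t,y')\|_{2V}\le\sqrt2\,\big(|x-x'|^{1/2}+|y-y'|^{1/2}\big). \tag{6}$$

**One-point tails.** Let $\Upsilon_\tau=(\tau/2)^{-1/3}(\log Z(0,0;\tau,0)+\tau/24)$.

- **(T1)** For each $\tau_0>0$, the family $(\Upsilon_\tau)_{\tau\ge\tau_0}$ is tight. It satisfies $\mathbb P(\Upsilon_\tau\ge r)\le Ce^{-cr^{3/2}}$ for $r\ge0$, with constants depending only on $\tau_0$ [CG, Proposition 1.10 and Theorem 1.11].
- **(T2)** Suppose $r,\tau\to\infty$. Then $\log\mathbb P(\Upsilon_\tau\ge r)\sim-\frac43r^{3/2}$ if $r/\tau^{2/3}$ tends to zero [CG, Theorem 1.11(i)] or to a positive constant [DT1].
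- **(T3)** If $N,H\to\infty$ and $r>0$, the events $\{|\mathsf g(0,0;1,0)-r|\le\varepsilon\}$ have rate $\kappa r^{3/2}$ [LT2, Theorem 1.1 with $n=1$].

**Restricted partition functions.** The following standard construction is in the spirit of [QRV]. Let $B(Tr)=NT\beta_r$ be the unscaled bridge. For a Borel set $A$ of bridge trajectories, let $\mathcal Z_u[A]$ be the Wiener chaos series whose $n$th kernel is the density of $\mathsf P_u(A;\,B(r_1)\in dz_1,\dots,B(r_n)\in dz_n)$. These kernels are dominated by those of $\mathcal Z_u$, so the series converges in $L^2$. It is characterized by
$$\mathbb E\big[\mathcal Z_u[A]\,e^{\eta(\phi)-\|\phi\|_{L^2}^2/2}\big]=\mathsf E_u[\mathbf 1_Ae^{a(\phi)}],\qquad a(\phi)=\int_{Ts}^{Tt}\phi(r,B(r))\,dr,$$
for bounded, compactly supported $\phi$.

Let $\phi_j$ be the $L^2$-normalized indicators of finitely many disjoint boxes, and put $\xi_j=\eta(\phi_j)$. The characterization gives
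$$\mathbb E\big[\mathcal Z_u[A]\mid(\xi_j)\big]=\mathsf E_u\Big[\mathbf 1_A\exp\sum_j\big(a(\phi_j)\xi_j-\tfrac12a(\phi_j)^2\big)\Big].$$
Along refining, exhausting dyadic grids, these martingales converge to $\mathcal Z_u[A]$. We use three consequences.

- **(R1)** $\mathcal Z_u[A]$ is nonnegative, additive in $A$, and has mean $\mathsf P_u(A)$. It is therefore almost surely subadditive along any given sequence of sets. If $A$ confines the bridge to a region, $\mathcal Z_u[A]$ depends only on the noise in that region.
- **(R2)** If $A$ depends only on $\beta_r,\beta_{r'}$, with $r<r'$, then the characterization and the Markov property give
$$\frac{\mathcal Z_u[A]}{\mathcal Z_u}=\mathsf E_u\Big[\mathbf 1_A\,e^{H(\mathsf g(s,x;r,\beta_r)+\mathsf g(r,\beta_r;r',\beta_{r'})+\mathsf g(r',\beta_{r'};t,y)-\mathsf g(u))}\Big].$$
- **(R3)** Each $\log\mathcal Z_u$ is an almost sure limit of convex nondecreasing functions of the independent Gaussians $\xi_j$. In particular the $\mathsf g(u)$ are associated [EPW]:
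$$\mathbb P(\mathsf g(u_i)\ge r_i,\ i\le k)\ge\prod_{i\le k}\mathbb P(\mathsf g(u_i)\ge r_i).$$

Put $G_\tau=\log\mathcal Z(0,0;\tau,0)+\tau/24$ and $\sigma(\tau)=\tau^{1/4}+\tau^{1/3}$. Then $\mathsf g(u)$ has the law of $G_{T|u|}/H$.

**Lemma 5.** *For all $\tau,r>0$ and $k\ge2$,*
$$\mathbb P(G_\tau\le-r)\le2e^{-cr^2/\sigma(\tau)^2},\qquad\|G_\tau\|_k\le C\sigma(k^2\tau).$$

*Proof.* Put $\theta=k^2\tau$ and $\mathcal Z=\mathcal Z(0,0;\tau,0)$.

*Positive part.* For $\tau\ge1$, (T1) gives $\|G_\tau^+\|_k\le C\theta^{1/3}$. Now let $\tau\le1$. The $n$th chaos of $\mathcal Z$ has second moment $\sqrt\pi(\tau/4)^{n/2}/\Gamma(\frac{n+1}2)$. By hypercontractivity,
$$\|\mathcal Z-1\|_k\le\sum_{n\ge1}\big((C\theta)^n/n!\big)^{1/4}. \tag{7}$$
If $\theta\le64$, the bound $G_\tau^+\le|\mathcal Z-1|+\tau/24$ gives $\|G_\tau^+\|_k\le C\theta^{1/4}$.

If $\theta>64$, let $q=(k/\tau)^{1/3}$. Then $q\ge2$ and $q^2\tau\ge4$. Using (7) with $q$ in place of $k$ gives $\mathbb Ee^{qG_\tau}\le e^{Cq^3\tau}=e^{Ck}$. Since $(G_\tau^+)^k\le(k/q)^ke^{qG_\tau}$, we get $\|G_\tau^+\|_k\le Ck/q=C\theta^{1/3}$.

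*Negative part.* We use convexity as in [PV]. By (7) for small $\tau$ and (T1) otherwise, there is $C_0$ with $\mathbb P(|G_\tau|\ge C_0\sigma(\tau))\le\frac14$ for all $\tau$. Put $b=2C_0\sigma(\tau)$. The convex approximants $F$ of $G_\tau$ from (R3) eventually satisfy $\mathbb P(|F|\ge b)\le\frac13$.

Let $\mathcal N$ be the standard normal distribution function and $a=\mathcal N^{-1}(\frac23)$. By Ehrhard's inequality [Eh], the function $r\mapsto\mathcal N^{-1}(\mathbb P(F\le r))$ is concave. It is at most $-a$ at $-b$ and at least $a$ at $b$. Hence $\mathbb P(F\le-r)\le\mathcal N(-ar/b)$ for $r\ge b$.

Passing to the limit proves the tail bound, which is trivial for $r\le b$ if $c$ is small. It implies $\|G_\tau^-\|_k\le C\sqrt k\,\sigma(\tau)\le C\sigma(\theta)$. ∎

**Lemma 6.** *We have $\|\mathsf g(u)\|_V\le C|u|^{1/4}$. Under (1), for $|u|>0$ and $r>0$,*
$$\frac1V\log\mathbb P(\mathsf g(u)\le-r)\to-\infty,\qquad\frac1V\log\mathbb P(\mathsf g(u)\ge r)\to-\frac{\kappa r^{3/2}}{|u|^{1/2}}.$$

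*Proof.* The first two claims follow from Lemma 5, because $V^2T=H^3$ and $H^2/\sigma(T)^2\ge\frac14\min(VH^{1/2},V^{4/3})$.

For the last claim, replacing $T$ by $T|u|$ reduces to $u=(0,0;1,0)$. Passing to subsequences, we may assume that $N$ converges in $[0,\infty]$. If the limit is finite, then $T\to\infty$ and the event is $\{\Upsilon_T\ge2^{1/3}V^{2/3}r+o(1)\}$, so (T2) applies. If $N\to\infty$, use (T3), a finite covering of $[r,M]$, and $\mathbb P(\mathsf g(u)>M)\le(C/M)^V$. ∎

## 3. Regularity and localization

Let $\Delta_R=\{u\in\Delta:|x|,|y|\le R\}$ and $g^{(R)}(s,x;t,y)=g(s,Rx;t,Ry)$. Define
$$\|g\|_*=\sup_{R\in\{1,2,4,\dots\}}R^{-1}\|g^{(R)}\|_{C^{1/16}(\Delta_1)},\qquad\mathcal K_M=\{g:\|g\|_*\le M\}.$$
The set $\mathcal K_M$ is compact in $C(\Delta)$, and
$$|g(u)|\le2M(1+|x|+|y|)\qquad\text{for }g\in\mathcal K_M. \tag{8}$$

We use Kolmogorov's criterion in the following form, which the usual dyadic chaining gives. Suppose a continuous process on a box in $\mathbb R^n$ satisfies $\|X_a-X_b\|_k\le L|a-b|^\alpha$, with $k\ge4n/\alpha$. Then its $\frac\alpha2$-Hölder seminorm has $L^k$ norm at most $CL$, where $C$ does not depend on $k$.

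**Proposition 7.** *There is a universal $C$ with $\mathbb P(\mathsf g\notin\mathcal K_M)\le(C/M)^V$ whenever $H\ge1$ and $V\ge128$.*

*Proof.* Let $R\ge1$, $u\in\Delta_R$, $s\le r<t$ and $\delta=t-r$. We claim that
$$\|\mathsf g(u)-\mathsf g(s,x;r,y)\|_V\le CR^{1/2}\delta^{1/8}. \tag{9}$$
If $|u|\le\delta^{1/2}$, this follows from Lemma 6.

Otherwise, let $z$ be the position of the chord at time $r$, so that $|z-y|\le2R\delta^{1/2}$. Put
$$F(w)=\mathsf g(s,x;r,z+w)+\mathsf g(r,z+w;t,y),\qquad A=\sup_w\frac{|F(w)-F(0)|}{\delta^{1/2}+|w|}.$$
By (6) and Kolmogorov's criterion, $\|\sup_{|w|\le\ell}|F(w)-F(0)|\,\|_{2V}\le C\ell^{1/2}$ for every $\ell>0$. Summing over $\ell=2^j\delta^{1/2}$, $j\ge0$, gives $\|A\|_{2V}\le C\delta^{-1/4}$.

By (5), $\mathsf g(u)=H^{-1}\log\mathsf Ee^{HF(\zeta)}$, where $\zeta$ is a centered Gaussian with variance at most $\delta/H$. A standard Gaussian $\xi$ satisfies $\mathsf Ee^{a|\xi|}\le e^{a+a^2/2}$ for $a\ge0$. Using this for the upper bound and Jensen's inequality for the lower bound, we get
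$$|\mathsf g(u)-F(0)|\le2A\delta^{1/2}+\tfrac12A^2\delta .$$
The right side has $L^V$ norm at most $C\delta^{1/4}$. By Lemma 6 and (6), $\|F(0)-\mathsf g(s,x;r,y)\|_V\le CR^{1/2}\delta^{1/4}$. This proves (9). Time reversal gives the same bound in the variable $s$.

Extend $\mathsf g$ by zero to $s>t$. By (6) and (9), $\mathsf g^{(R)}$ satisfies Kolmogorov's criterion on $([0,1]\times[-1,1])^2$ with $\alpha=\frac18$, $k=V$ and $L=CR^{1/2}$. It vanishes at $s=t$, so its full Hölder norm has $L^V$ norm at most $CR^{1/2}$. Summing over dyadic $R$ gives $\mathbb E\|\mathsf g\|_*^V\le C^V$. Now apply Markov's inequality. ∎

Replacing $N$ by $aN$ replaces $V$ by $a^3V$ and $\mathsf g$ by $a^{-2}\mathsf g^{(a)}$. So Proposition 7 and (8) also give, for all $a\ge1$,
$$\mathbb P\big(|\mathsf g(u)|\le C(a^2+a|x|+a|y|)\text{ for all }u\in\Delta\big)\ge1-e^{-a^3V}. \tag{10}$$

**Lemma 8.** *Given $M,R\ge1$ and $w>0$, there is $\delta_0>0$, independent of $N$ and $T$, with the following property. Let $u\in\Delta_R$ with $0<|u|\le\delta_0$, and let $A_u$ be the event that $\beta$ stays within $w/2$ of the chord. Then $\mathcal Z_u[A_u]\ge\frac12\mathcal Z_u$ almost surely on $\{\mathsf g\in\mathcal K_M\}$.*

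*Proof.* Let $\tilde\beta$ be $\beta$ minus the chord. Put $w_n=c_0w2^{-n/4}$, with $c_0$ chosen so that $\sum_{n\ge1}w_n=w/2$. Divide $[s,t]$ into $2^n$ equal intervals. Let $A_{n,i}$ be the event that $|\tilde\beta_{r'}-\tilde\beta_r|>w_n$, where $[r,r']$ is the $i$th interval. Chaining and the Gaussian tail bound give
$$A_u^c\subset\bigcup_{n\ge1}\bigcup_{i\le2^n}A_{n,i},\qquad\mathsf P_u(A_{n,i})\le2\exp(-cHw^22^{n/2}/|u|).$$
On $\{\mathsf g\in\mathcal K_M\}$, (8) bounds the exponent in (R2) by $CMH(R+|\tilde\beta_r|+|\tilde\beta_{r'}|)$. Both Gaussians have variance at most $1/H$. So Cauchy–Schwarz and (R1) give
$$\frac{\mathcal Z_u[A_u^c]}{\mathcal Z_u}\le\sum_{n\ge1}2^n\exp\big(H[C_{M,R}-cw^22^{n/2}/|u|]\big).$$
For small $|u|$ this is at most $\frac12$, uniformly in $H\ge1$. ∎

## 4. Proof of Theorem 1

By Proposition 7, $\mathsf g$ is exponentially tight. Hence every subsequence has a further subsequence along which an LDP holds with a good rate function $J$ [DZ, Lemma 4.1.23]. It suffices to show that every such $J$ is the function described in Theorem 1. We work along such a subsequence.

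### 4.1 Constraints on fields of finite rate

Call $u_1,\dots,u_k$ *$w$-separated* if any two of their chords are more than $w$ apart at every time interior to both time intervals.

**Lemma 9.** *Let $J(g)<\infty$ and $e=d+g$. Then:*

1. *$g\ge0$, and $g(u)=0$ when $|u|=0$.*
2. *$e(s,x;t,y)=\max_z\{e(s,x;r,z)+e(r,z;t,y)\}$ for $s<r<t$.*
3. *If the time intervals of $u_1,\dots,u_k$ have disjoint nonempty interiors, then*
$$\kappa\sum_i g(u_i)^{3/2}|u_i|^{-1/2}\le J(g). \tag{11}$$
4. *Given $R$ and $w$, there is $\delta_0>0$ such that (11) holds for all $w$-separated families in $\Delta_R$ with $0<|u_i|\le\delta_0$.*

*Proof.* Every open set containing $g$ has probability at least $e^{-V(J(g)+o(1))}$. So (1) follows from Lemma 6. Fix $M$ with $\mathbb P(\mathsf g\notin\mathcal K_M)\le e^{-V(J(g)+1)}$.

Every neighborhood of $g$ then eventually meets $\mathcal K_M$ in a set of positive probability. So there are $g_n\to g$ in $\mathcal K_M$ that satisfy (5) with parameters $H_n\to\infty$. The density of $\beta_r$ is a constant times
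$$\sqrt H\exp\big(H[d(s,x;r,z)+d(r,z;t,y)-d(u)]\big).$$
Laplace's method, with tails controlled by (8), gives (2).

For (4), take $\delta_0$ from Lemma 8 and discard the $u_i$ with $g(u_i)=0$. The tubes defining the events $A_{u_i}$ overlap only in null sets. By (R1), the $\mathcal Z_{u_i}[A_{u_i}]$ are independent. They are at most $\mathcal Z_{u_i}$, and on $\{\mathsf g\in\mathcal K_M\}$ they are at least $\frac12\mathcal Z_{u_i}$. Once $H^{-1}\log2<\varepsilon$, it follows that
$$\mathbb P(\mathsf g(u_i)>g(u_i)-\varepsilon\ \text{for all }i)\le e^{-V(J(g)+1)}+\prod_i\mathbb P(\mathsf g(u_i)\ge g(u_i)-2\varepsilon).$$
The event on the left is an open condition satisfied by $g$. Apply Lemma 6 and let $\varepsilon\to0$ to get (11).

The proof of (3) is the same, since there the $\mathsf g(u_i)$ are themselves independent. ∎

### 4.2 Every field of finite rate comes from a network

For a path $\gamma$, write $\gamma_{a,b}=(a,\gamma_a;b,\gamma_b)$. Given $e=d+g$, define
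$$L_\gamma(s,t)=\inf_\pi\sum_{[a,b]\in\pi}e(\gamma_{a,b}),$$
where $\pi$ runs over finite partitions of $[s,t]$.

**Proposition 10.** *If $J(g)<\infty$, there is a network $\rho$ with $g=g_\rho$ and $K(\rho)\le J(g)$, such that for all $\gamma$ and $s<t$,*
$$L_\gamma(s,t)=\int_s^t\big(\rho(r,\gamma_r)-\tfrac12\dot\gamma_r^2\big)dr. \tag{12}$$
*The supremum defining $e_\rho$ is attained.*

*Proof.* By Lemma 9(3) and Hölder's inequality, families with non-overlapping time intervals satisfy
$$\sum_ig(u_i)\le(J(g)/\kappa)^{2/3}\Big(\sum_i|u_i|\Big)^{1/3}. \tag{13}$$

*Step 1: a density along each path.* Under refinement of partitions, the sums of $e(\gamma_{a,b})$ decrease to $L_\gamma(s,t)$, by Lemma 9(2). The sums of $d(\gamma_{a,b})$ decrease to $-\frac12\int_s^t\dot\gamma^2$. So $L_\gamma(s,t)+\frac12\int_s^t\dot\gamma^2$ is the limit of the sums of $g(\gamma_{a,b})$. This interval function is nonnegative and additive, and by (13) it is absolutely continuous. Thus there is a Borel function $\rho_\gamma\ge0$ with
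$$L_\gamma(s,t)=\int_s^t\big(\rho_\gamma-\tfrac12\dot\gamma^2\big).$$

*Step 2: the densities are consistent.* The defect $D(s,t)=e(\gamma_{s,t})-L_\gamma(s,t)$ is nonnegative. It satisfies $D(a,t)\ge D(a,s)+D(s,t)$ for $a<s<t$. So $D(a,\cdot)$ is nondecreasing, and its derivative almost everywhere dominates
$$D^*(s)=\limsup_{t\downarrow s}\frac{D(s,t)}{t-s}.$$
Hence $\int_a^bD^*\le D(a,b)$. Summing over a partition of $[0,1]$ and taking the infimum over partitions gives $D^*=0$ almost everywhere.

By definition,
$$g(\gamma_{s,t})=D(s,t)+\int_s^t\rho_\gamma-\frac12\Big(\int_s^t\dot\gamma^2-\frac{(\gamma_t-\gamma_s)^2}{t-s}\Big). \tag{14}$$
Lebesgue's differentiation theorem now gives
$$\rho_\gamma(s)=\lim_{t\downarrow s}\frac{g(\gamma_{s,t})}{t-s}\qquad\text{for almost every }s.$$
All but countably many points of $\{\gamma=\gamma'\}$ are limits from the right of points of this set. Therefore $\rho_\gamma=\rho_{\gamma'}$ almost everywhere on $\{\gamma=\gamma'\}$.

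*Step 3: the cost bound.* Let $\Gamma=(\gamma^j)$ be a countable family of paths. Define the relatively open sets
$$O_j=\{t:\gamma^j_t\ne\gamma^i_t\text{ for all }i<j\}.$$
Put $\rho^\Gamma(t,\gamma^j_t)=\rho_{\gamma^j}(t)$ for $t\in O_j$, and $\rho^\Gamma=0$ elsewhere. By Step 2, this network does not depend on the order of $\Gamma$ and increases with $\Gamma$. We claim that
$$K(\rho^\Gamma)=\kappa\sum_j\int_{O_j}\rho_{\gamma^j}^{3/2}\le J(g).$$

For $j\le n$, let $F_j\subset O_j$ be a finite union of closed dyadic intervals. By compactness there is $w>0$ with $|\gamma^i-\gamma^j|>3w$ on $F_j$ whenever $i<j\le n$. For large $m$, cut each $F_j$ into dyadic intervals $[a,b]$ of length $2^{-m}$. The resulting $\gamma^j_{a,b}$ form a $w$-separated family in a fixed $\Delta_R$. Lemma 9(4) gives
$$\kappa\sum_{j\le n}\ \sum_{[a,b]\subset F_j}(b-a)\Big(\frac{g(\gamma^j_{a,b})}{b-a}\Big)^{3/2}\le J(g).$$
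As $[a,b]$ shrinks to $t$, (14) and $D\ge0$ show that the quotient has lower limit at least $\rho_{\gamma^j}(t)$, for almost every $t$. Fatou's lemma gives $\kappa\sum_{j\le n}\int_{F_j}\rho_{\gamma^j}^{3/2}\le J(g)$. Let $F_j\uparrow O_j$ and $n\to\infty$ to get the claim.

*Step 4: a maximal family.* The supremum of $K(\rho^\Gamma)$ over countable $\Gamma$ is attained, by the union of a maximizing sequence. Let $\rho=\rho^\Gamma$ for a maximizer. For any path $\gamma$, the network $\rho^{\Gamma\cup\{\gamma\}}$ dominates $\rho$ and has the same finite cost, so the two coincide. Thus $\rho_\gamma(t)=\rho(t,\gamma_t)$ almost everywhere, which is (12).

*Step 5: $e=e_\rho$.* Since $e(\gamma_{s,t})\ge L_\gamma(s,t)$, we have $e\ge e_\rho$.

Conversely, fix $u$. Bisect its time interval repeatedly, each time choosing a maximizer in Lemma 9(2). At every level, the sum of $e$ over the pieces equals $e(u)$. By (13), the polygonal paths through the chosen points satisfy
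$$\tfrac12\int\dot\gamma^2=\sum g-e(u)\le(J(g)/\kappa)^{2/3}-e(u).$$
They therefore converge uniformly to a path $\gamma$ through all the chosen points.

By monotonicity under refinement, $\sum e(\gamma_{a,b})=e(u)$ for every partition made of bisection times. By continuity, the same holds for all partitions. So $L_\gamma(s,t)=e(u)$. Hence $e_\rho(u)=e(u)$, and $\gamma$ attains the supremum. ∎

### 4.3 Every network has the right rate

Let $\rho$ be a network with $K(\rho)<\infty$, carried by paths $\gamma^j$. With $O_j$ as in Step 3, put $\rho_j(t)=\rho(t,\gamma^j_t)\mathbf 1_{O_j}(t)$. Then $K(\rho)=\kappa\sum_j\int\rho_j^{3/2}$.

Let $S_n\subset C(\Delta)$ be the closed set defined by the constraints
$$g(\gamma^j_{a,b})\ge\int_a^b\rho_j \tag{15}$$
for $j\le n$ and those dyadic intervals of length $2^{-n}$ on which the right side is positive. Association (R3), Lemma 6 and Jensen's inequality give
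$$\liminf\frac1V\log\mathbb P(\mathsf g\in S_n)\ge-\kappa\sum_{j\le n}\sum_{[a,b]}\frac{(\int_a^b\rho_j)^{3/2}}{(b-a)^{1/2}}\ge-K(\rho).$$
By the LDP upper bound and goodness of $J$, there is $g_n\in S_n$ with $J(g_n)\le K(\rho)$. Since $g_n\ge0$, it also satisfies (15) when the right side is zero.

Now use Lemma 9(2) and the inequality $d(\gamma_{a,b})\ge-\frac12\int_a^b\dot\gamma^2$. They give
$$(d+g_n)(\gamma^j_{a,b})\ge\int_a^b\big(\rho_j-\tfrac12(\dot\gamma^j)^2\big)$$
for $j\le n$ and all $a<b$ in $2^{-n}\mathbb Z\cap[0,1]$.

Let $g'$ be a limit point of $(g_n)$. Then $J(g')\le K(\rho)$. By continuity, $g'$ satisfies the last inequality for all $j$ and all $a<b$. Let $\rho'$ be the network that Proposition 10 assigns to $g'$. Summing the inequality over partitions and using (12) gives
$$\int_a^b\rho'(t,\gamma^j_t)\,dt\ge\int_a^b\rho_j\qquad\text{for all }j\text{ and }a<b.$$
Hence $\rho'\ge\rho$ outside a null set of times, and
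$$K(\rho)\le K(\rho')\le J(g')\le K(\rho)<\infty .$$
This forces $\rho'=\rho$. Therefore $g_\rho=g'\in C(\Delta)$ and $J(g_\rho)=K(\rho)$. By Proposition 10, $J=\infty$ at every other field. Theorem 1 follows. ∎

## 5. Heights, moments and limit shapes

**Proof of Theorem 2.** Fix an initial datum. For $\|g\|_*<\infty$, define $\Psi_H(g)$ by the formula for $\mathsf h^\nu$ with $g$ in place of $\mathsf g$. Put
$$\Psi(g)(t,y)=\sup_x\{f(x)+(d+g)(s,x;t,y)\}.$$
By (2), eventually $0<\int e^{-Hx^2/8}d\nu<\infty$. By (8) and dominated convergence, $\Psi_H(g)$ is then finite and continuous.

Suppose $g_n\to g$ in $\mathcal K_M$ and $(t_n,y_n)\to(t,y)$ with $t>s$. By (8), for each $\varepsilon>0$ we eventually have
$$|(d+g_n)(s,x;t_n,y_n)-(d+g)(s,x;t,y)|\le\varepsilon(1+x^2)\quad\text{for all }x.$$
Apply (2) to $(d+g)(s,\cdot\,;t,y)\pm\varepsilon(1+x^2)$, and let $\varepsilon\to0$ using the growth bound on $f$. This shows that, along any subsequence of the parameters, both $\Psi_{H_n}(g_n)(t_n,y_n)$ and $\Psi(g_n)(t_n,y_n)$ converge to $\Psi(g)(t,y)$.

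So $\Psi$ is continuous on each compact set $\mathcal K_M$, and $\Psi_H\to\Psi$ uniformly there. By Proposition 7, the complement of $\mathcal K_M$ has arbitrarily large exponential cost. The contraction principle and Theorem 1 give (a).

Let $Y_i=\mathsf h^{\nu_i}(t_i,y_i)$. On the event in (10), $|\mathsf g(s_i,x;t_i,y_i)|\le C'a^2+x^2/4$ for all $x$. By (2) with $\varphi=d(s_i,\cdot\,;t_i,y_i)\pm x^2/4$, we eventually have
$$\mathbb P(|Y_i|>C''a^2)\le e^{-a^3V}\qquad\text{for all }a\ge1.$$
Hence $\limsup V^{-1}\log\mathbb Ee^{\lambda V|Y_i|}<\infty$ for every $\lambda>0$. The product in (3) is $\exp(V\sum_im_iY_i)$, so Varadhan's lemma [DZ, Theorem 4.3.1] gives (3).

If all $m_i>0$, write each $h^{f_i}_\rho$ as a supremum over paths and exchange the suprema. For fixed paths, the part depending on $\rho$ is
$$\int_0^1\sum_x\big(m(r,x)\rho(r,x)-\kappa\rho(r,x)^{3/2}\big)dr.$$
Its summand is maximized by the network $\rho=m^2/8$, with value $m^3/24$. This gives (4). ∎

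**Proof of Corollary 3.** We use a standard consequence of an LDP with a good rate function. The events that a continuous constraint holds within $\varepsilon$ have rate equal to the constrained minimum. If that minimum is finite, then for small $\varepsilon$ the conditional probability of lying outside a given neighborhood of the minimizers is exponentially small.

(a) In our normalization, the deterministic result [DT2, Theorem 1.1(1)] states that
$$\inf\{K(\rho):e_\rho(0,0;1,\cdot)|_\Lambda=\psi\}=\mathcal E_*,$$
and that every minimizer satisfies $e_\rho(0,0;\cdot)=h_*$. Combine this with Theorem 1.

(b) Put $a=r+\frac12$. The constraint is $\max_\pm e_\rho(0,\pm1;1,0)=r$. Suppose $K(\rho)<\infty$ and $e_\rho(0,-1;1,0)=r$. By Section 4 there is an optimal path $\gamma$, and it satisfies
$$\int_0^1\rho(t,\gamma_t)\,dt=r+\tfrac12\int_0^1\dot\gamma^2\ge a,$$
with equality only if $\gamma$ is straight. By Jensen's inequality, $K(\rho)\ge\kappa a^{3/2}$, with equality only if $\rho=\rho_-$. The other source is symmetric. Both $\rho_\pm$ satisfy the constraint, so they are exactly the minimizers. The same computation shows that $e_{\rho_\pm}(0,\pm1;\cdot)$ are the one-delta limit shapes of [LT2].

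Next we identify the height for $\rho_-$. A path from $(0,1)$ collects nothing from $\rho_-$ before it first reaches $x=0$. If it does reach $x=0$, reflecting its initial part gives a path from $(0,-1)$ with the same energy and at least the same reward. So the height is $h_-$. Likewise $\rho_+$ gives $h_+$.

At $(t,x)=(\frac12,-\frac12)$ we have $h_-=\frac a2-\frac14$, whereas $h_+\le\max\{-\frac14,\frac a2-\frac94\}$. So the two events in (b) are disjoint for large $R$. For small $\varepsilon$, their union has conditional probability tending to one. By reflection symmetry they have equal conditional probabilities. ∎

## 6. Proof of Theorem 4

We combine the variational method for this joint limit (see [BC] for regular drifts) with monotonicity of the drift. Convexity was used for the zero-noise limit of rank-based diffusions in [JR].

Let $F$ be bounded and Lipschitz for the bounded-Lipschitz metric. By [DE, Corollary 1.2.5], it suffices to show that the rate function is good and that
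$$-\frac1V\log\mathbb Ee^{-VF(\Pi^N)}\to\inf_{\Pi_0=\mu}(\mathcal J+F).$$
Let $\mathcal A_N$ be the set of empirical measures of $N$ paths started at $x_1,\dots,x_N$.

*Step 1: the rate function.* Let $\gamma,\gamma',\gamma''$ be independent with law $\Pi$, and suppose $\mathsf E\int\dot\gamma^2<\infty$. Expanding the square gives
$$\mathcal J(\Pi)=\mathsf E\Big[\frac12\int_0^1\dot\gamma^2+\frac14|\gamma_s-\gamma'_s|\Big|_{s=0}^{s=1}+\frac1{24}\operatorname{Leb}\{s:\gamma_s,\gamma'_s,\gamma''_s\text{ not all equal}\}\Big]. \tag{16}$$
The second term comes from symmetrizing the cross term. For the third, the cyclic sum of $\operatorname{sgn}(x'-x)\operatorname{sgn}(x''-x)$ is $0$ if $x=x'=x''$ and $1$ otherwise. This is the path-space form of an identity in [T].

Since $|\Phi|\le\frac12$, we have $\mathsf E\int\dot\gamma^2\le4\mathcal J+\frac12$. So a family with bounded $\mathcal J$ and tight initial marginals is tight. The first and third integrands in (16) are nonnegative and lower semicontinuous. The second is continuous, and is uniformly integrable when $\mathsf E\int\dot\gamma^2$ is bounded. Hence $\mathcal J$ is lower semicontinuous and the rate function is good.

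*Step 2: $\inf_{\mathcal A_N}(\mathcal J+F)\to\inf_{\Pi_0=\mu}(\mathcal J+F)$.* The lower bound follows from Step 1.

For the upper bound, let $\Pi_0=\mu$ and $\mathcal J(\Pi)<\infty$. Take independent samples $\xi_1,\xi_2,\dots$ from $\Pi$. By the strong law of large numbers, their empirical measures converge to $\Pi$, and the first and third terms of (16) converge too.

Relabel the first $N$ samples so that their starting points are in the same order as the $x_i$. Both quantile functions converge almost everywhere to that of $\mu$. So there are $\varepsilon_N\downarrow0$ such that $|\xi_i(0)-x_i|\le\varepsilon_N$ for all but $\varepsilon_NN$ indices. For these indices, add $(x_i-\xi_i(0))(1-s/\varepsilon_N)_+$ to $\xi_i$. Replace each remaining path by the constant $x_i$.

The new empirical measures lie in $\mathcal A_N$ and still converge to $\Pi$. The first term of (16) increases by at most $o(1)$, and the third changes by $O(\varepsilon_N)$. The second converges by uniform integrability. This proves the upper bound.

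*Step 3: removing the noise.* Let $W(x)=\frac1{2N}\sum_{i<j}|x_i-x_j|$ on $\mathbb R^N$, and put $b_i(x)=\frac1{2N}\sum_j\operatorname{sgn}(x_j-x_i)$. Then $W$ is convex and $b(x)\in-\partial W(x)$. The Boué–Dupuis formula [BD] gives
$$-\frac1V\log\mathbb Ee^{-VF(\Pi^N)}=\inf_v\mathbb E\Big[\frac1{2N}\int_0^1|v|^2+F\Big(\frac1N\sum_i\delta_{\gamma_i^v}\Big)\Big]. \tag{17}$$
Here $v$ runs over progressively measurable controls with $\int|v|^2$ bounded, and $d\gamma^v=(b(\gamma^v)+v)\,ds+H^{-1/2}dB$.

Let $\xi$ be the unique solution of $\dot\xi\in v-\partial W(\xi)$ with the same starting point [Br, Theorem 3.6], and let $\Xi$ be its empirical measure. Put $Y=\gamma^v-\xi-H^{-1/2}B$. Then $|\dot Y_i|\le1$, and monotonicity of $\partial W$ gives $\langle\gamma^v-\xi,\dot Y\rangle\le0$. So
$$\langle Y,\dot Y\rangle\le H^{-1/2}\sum_i|B_i|,\qquad\text{and hence}\qquad\frac1N\sum_i\mathbb EY_i(s)^2\le CH^{-1/2}.$$
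A $1$-Lipschitz function with $Y_i(0)=0$ satisfies $\|Y_i\|_\infty^3\le3\int_0^1Y_i^2$. Therefore
$$\frac1N\sum_i\mathbb E\|\gamma^v_i-\xi_i\|_\infty\le CH^{-1/6},$$
uniformly in $v$. Up to $o(1)$, we may thus replace the empirical measure in (17) by $\Xi$.

Any $N$-tuple of paths $\xi$ started at $(x_i)$ arises from the control $v=\dot\xi-b(\xi)$, at cost exactly $\mathcal J(\Xi)$. So (17) is at most $\inf_{\mathcal A_N}(\mathcal J+F)+o(1)$.

Conversely, every element of $-\partial W(x)$ has coordinates $\frac1{2N}\sum_j\sigma_{ij}$, where $\sigma$ is antisymmetric and $\sigma_{ij}=\operatorname{sgn}(x_j-x_i)$ when $x_i\ne x_j$. Its average over the cluster $\{k:x_k=x_i\}$ is therefore $b_i(x)$. At almost every time, coinciding paths have equal velocities. So $\dot\xi_i-b_i(\xi)$ is the average of $v$ over the cluster of $i$. Jensen's inequality gives $\mathcal J(\Xi)\le\frac1{2N}\int|v|^2$.

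Hence (17) equals $\inf_{\mathcal A_N}(\mathcal J+F)+o(1)$, and Step 2 completes the proof. ∎
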